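\documentclass[12pt,oneside,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\theoremstyle{remark}
\newtheorem*{pf}{Proof}
\newtheorem*{nota}{Notation}

\newcommand{\tensor}{\otimes}
\newcommand{\isom}{\cong}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{\mathbf R}
\newcommand{\LL}{\mathbf L}
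\newcommand{\Ltensor}{\mathbin{\buildrel{\mathbf L}\over{\tensor}}}

\begin{document}

\title[]{Fourier-Mukai partners of rational varieties need not have rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any number field we construct a smooth projective variety which is birational to $\bP^4$ and is derived equivalent to a variety with no rational point. The second variety becomes rational over every completion of the field.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ and $Y$ be smooth projective varieties over a field $k$. An object $\PP$ of the derived category of $X\times Y$ determines a functor
$$\Phi:D(Y)\lra D(X),\qquad \Phi(-)=\R\pi_{X,*}(\PP\Ltensor\pi_Y^*(-)),$$
and one says that $X$ and $Y$ are {\it Fourier-Mukai partners} if $\PP$ can be chosen so that $\Phi$ is an equivalence. Such a pair of varieties share many of their invariants, and Esnault asked whether a rational point on one forces a rational point on the other.

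\smallskip

The answer is yes for curves of genus one [3], and for K3 surfaces over certain fields [10]. It is no in general: Addington, Antieau, Frei and Honigs [1] found counterexamples among torsors over Abelian varieties and among hyperk\"ahler fourfolds. Those varieties have trivial canonical bundle. One might still hope for a positive answer for rationally connected varieties, or at the very least when $X$ is rational over $k$. We show that it fails even then.

\begin{thm}
\label{main}
Over every number field $k$ there is a pair of Fourier-Mukai partners $X$ and $Y$, of dimension four, such that $X$ is birational to $\bP^4_k$ and $Y$ has no rational point. The variety $Y$ is rational over every completion of $k$, but has no zero-cycle of odd degree.
\end{thm}

Multiplying by projective spaces gives examples in all higher dimensions. It follows that there is no property of the $k$-linear category $D(X)$ which is enjoyed by all rational varieties and which implies that $X$ is unirational over $k$, or even that $X(k)$ is non-empty. This contrasts with the case of del Pezzo surfaces of degree at least five, whose rationality can be read off from the derived category [5]. Particular categorical tests were already known to fail. A full \'etale exceptional collection does not guarantee a rational point [6], and over $\C$ a full exceptional collection does not guarantee stable rationality [17].

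\smallskip

Theorem \ref{main} comes from a construction which works over any field of characteristic zero. For a non-zero element $c$ of a field $K$, write $N_c(K)$ for the subgroup of $K^*$ consisting of the non-zero values of $x^2-cy^2$.

\begin{thm}
\label{general}
Let $k$ be a field of characteristic zero, let $k(\sqrt a,\sqrt b)$ be an extension of degree four, and let $u\in k^*$. Then there are four-dimensional Fourier-Mukai partners $X$ and $Y$ over $k$ such that $X$ is rational, and such that for every field $K$ containing $k$

{\rm (a)} if one of $a$, $b$, $ab$ is a square in $K$, then $Y_K$ is rational,

{\rm (b)} if $Y_K$ has a zero-cycle of odd degree, then
$$u\in N_a(K)\,N_b(K)\,N_{ab}(K).$$
\end{thm}

The two varieties are compactified Jacobians, of even and odd degree, of a net of curves of genus two. The idea of comparing $\Pic^0$ with $\Pic^{g-1}$ by means of the theta line bundle is taken from [1]; see also [2]. It rests on the duality theorems of Arinkin [4] and of Melo, Rapagnetta and Viviani [14]. On each smooth fibre, the obstruction to a rational point is the one found by Poonen and Stoll [16]. What is new here is a net, lying on a blow-up of the quadric
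\begin{equation}
\label{quadric}
x_0^2-ax_1^2=u(x_2^2-bx_3^2),
\end{equation}
for which every fibre of $Y$ is obstructed while $X$ is birational to the Grassmannian of lines in $\bP^3$. We have not been able to decide whether there are examples of dimension three, or over $p$-adic fields.

\smallskip

Number fields are dealt with in Section 4. For many other fields the application of Theorem \ref{general} is immediate.

\begin{cor}
Let $k$ be the function field of a variety of positive dimension over a number field, or of a complex variety of dimension at least two. Then some rational fourfold over $k$ has a Fourier-Mukai partner with no rational point.
\end{cor}

\begin{pf}
Take the valuation attached to a prime divisor on a normal model of $k$. Its residue field has a biquadratic extension. Let $a$ and $b$ be units whose residues define such an extension, and let $u$ be a uniformizer. All elements of $N_a(k)$, $N_b(k)$ and $N_{ab}(k)$ have even valuation, so $u$ is not a product of them.
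\qed
\end{pf}

\begin{nota}
The field $k$ has characteristic zero, and $\bar k$ is an algebraic closure. Varieties are geometrically integral, and {\it rational} means birational to a projective space over the ground field. By $D(X)$ we mean the bounded derived category of coherent sheaves on $X$.

The class of a quaternion algebra in the Brauer group $\Br(K)$ is written $(c,x)$. It vanishes exactly when $x\in N_c(K)$, and every class split by $K(\sqrt c)$ has this form.
\end{nota}


\section{Curves of genus two on a del Pezzo surface}

In this section and the next, $S$ is a del Pezzo surface of degree two over $k$, equipped with a conic bundle $S\to\bP^1_k$ whose fibre class is denoted $f$. Our aim here is to construct $X$ and $Y$ as moduli spaces of sheaves on $S$.

\smallskip

We have $K_S^2=2$, $K_S\cdot f=-2$ and $f^2=0$. The system $|-K_S|$ has dimension two and no base points. Put
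$$H=-K_S+f.$$
This class is ample and free from base points, and
$$H^2=6,\qquad K_S\cdot H=-4,\qquad H\cdot f=2.$$
Hence the members of $|H|$ are connected curves of arithmetic genus two, and $|H|\isom\bP^5$ by Riemann-Roch and Kodaira vanishing. By the {\it degree} of a curve on $S$ we mean its intersection number with $-K_S$.

\begin{lemma}
\label{net}
Over $\bar k$, there is a closed subset of $|H|$ of dimension at most two outside which every curve is of one of the following types:

{\rm (i)} an integral curve,

{\rm (ii)} a union $V\cup D$ of two smooth integral curves meeting transversally in two points, where $f\cdot V=0$ and $V$ has degree one or two.
\end{lemma}

\begin{pf}
The integral curves of degree one are the $(-1)$-curves. We call them lines; there are finitely many.

Let $\ell$ be a line with $f\cdot\ell>0$. The sections of $-K_S$ and of $f$ restrict to two spaces of sections on $\ell$, each of dimension at least two. Comparing orders of vanishing at a point shows that their products span a space of dimension at least three. So the members of $|H|$ containing $\ell$ form a set of dimension at most two.

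If instead $f\cdot\ell=0$, then $\ell$ is a component of a singular fibre $\ell+\ell'$. The members of $|H|$ containing $\ell$ are the curves $\ell+D$ with $D\in|-K_S+\ell'|$. This last system is pulled back from the hyperplane sections of the cubic surface obtained by contracting $\ell'$. It has dimension three and no base points, and $D\cdot\ell=2$. By Bertini's theorem, the general such curve is of type (ii).

A non-integral member of $|H|$ containing no line is a sum of two integral curves of degree two. For an integral curve $A$ of degree two, adjunction shows that $A^2$ is even and non-negative. The Hodge index theorem shows that $A^2\leq 2$, with equality only if $A\in|-K_S|$. If $A^2=0$ then $A$ belongs to one of the finitely many pencils of conics on $S$, so sums of two such curves form a set of dimension at most two. There remain the curves $V+D$ with $V\in|f|$ and $D\in|-K_S|$. These are parameterised by $\bP^1\times\bP^2$, and the general one is of type (ii).
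\qed
\end{pf}

Let $C$ be a reduced connected projective curve over $\bar k$ with planar singularities. Assign a rational number $q_i$ to each component $C_i$, in such a way that $\chi=\sum q_i$ is an integer but the sum $q_Z$ over any proper non-empty subcurve $Z$ is not. The associated {\it fine compactified Jacobian} is the projective scheme parameterising torsion-free sheaves $E$ on $C$, of rank one on every component, such that $\chi(E)=\chi$ and $\chi(E_Z)>q_Z$ for all such $Z$. Here $E_Z$ is the restriction of $E$ to $Z$ modulo torsion.

\begin{thm}
\label{jac}
{\rm ([13], Theorem A)}
A fine compactified Jacobian of $C$ is connected, reduced, and locally a complete intersection of pure dimension $p_a(C)$. Its dualizing sheaf is trivial, and the line bundles form a dense open subset.
\qed
\end{thm}

Polarize $S$ by the class $A=-K_S+2f$. For $\chi\in\{-1,2\}$, let $M_\chi$ be the projective moduli space of $A$-semistable sheaves on $S$ of pure dimension one, with first Chern class $H$ and Euler characteristic $\chi$ (see [11], Chapter 4). Taking the Fitting support of a sheaf defines a morphism $M_\chi\to|H|$. Given a plane $B\subset|H|$, put
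$$X=M_{-1}\times_{|H|}B,\qquad Y=M_2\times_{|H|}B.$$
We write $\CC\to B$ for the universal curve, and $C_t$, $X_t$, $Y_t$ for the fibres over a geometric point $t$ of $B$. When $C_t$ is smooth, $X_t=\Pic^0(C_t)$ and $Y_t=\Pic^3(C_t)$.

\begin{prop}
\label{smooth}
For a general plane $B$ defined over $k$, the schemes $X$ and $Y$ are smooth projective varieties of dimension four. They are flat over $B$, and $X_t$ and $Y_t$ are fine compactified Jacobians of $C_t$ for all $t$.
\end{prop}

\begin{pf}
The planes defined over $k$ are dense in the Grassmannian, so we may work over $\bar k$. A general plane misses the closed set of Lemma \ref{net}. Every $C_t$ is then reduced, and a pure sheaf with Fitting support $C_t$ is the same thing as a torsion-free sheaf of rank one on $C_t$.

The same is true in families. A flat family over a $B$-scheme $T$ with Fitting support $\CC_T$ is annihilated by the equation of $\CC_T$. Conversely, a flat family of torsion-free sheaves of rank one on $\CC_T$ is invertible wherever $\CC_T\to T$ is smooth. Its Fitting support is therefore a relative Cartier divisor in $S\times T$ which agrees with $\CC_T$ outside a set finite over $T$, and hence everywhere.

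Now $A\cdot H=8$, while for a curve $V\cup D$ of type (ii) the number $A\cdot V$ is 1 or 2. Thus
$$q_V=\chi\,\frac{A\cdot V}{8},\qquad q_D=\chi-q_V$$
are not integers for either value of $\chi$. It follows that all semistable sheaves lying over $B$ are stable, and that the fibres are the fine compactified Jacobians defined by these numbers. On an integral curve there is no condition to check.

Let $E$ be any stable sheaf in $M_\chi$. A general section of $-K_S$ gives a map $E\tensor\omega_S\to E$ which is injective but not surjective. Since $E$ is simple, there can be no non-zero map $E\to E\tensor\omega_S$. By Serre duality $\Ext^2_S(E,E)=0$, so the stable locus of $M_\chi$ is smooth of dimension $H^2+1=7$. Bertini's theorem now shows that for general $B$ the projective schemes $X$ and $Y$ are smooth of dimension four. By Theorem \ref{jac} their fibres over $B$ are connected and two-dimensional, so $X$ and $Y$ are connected, and flat over $B$.
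\qed
\end{pf}

Fix such a plane $B$, and assume also, as we may, that it has no base points on $S$.

\begin{prop}
\label{sym}
The variety $X$ is birational over $k$ to $\Sym^2(S)$.
\end{prop}

\begin{pf}
Let $B'\subset B$ be the open set of smooth curves. Since these have genus two, the map $p+q\mapsto\OO_{C_t}(p+q-f)$ is a birational map from $\Sym^2(\CC_{B'}/B')$ to $X$. On the other hand, the net $B$ defines a finite surjective morphism $S\to\bP^2$, and its members are the inverse images of lines. So a general pair of points of $S$ lies on exactly one curve of the net, and this curve is smooth. Hence $\Sym^2(\CC_{B'}/B')\to\Sym^2(S)$ is birational too.
\qed
\end{pf}


\section{The transform}

We now prove that $X$ and $Y$ are Fourier-Mukai partners. The moduli space $Y$ will not be fine in the cases of interest, so some care is needed to obtain a kernel defined over $k$.

\smallskip

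The following theorem is due to Arinkin [4] for integral curves, and to Melo, Rapagnetta and Viviani ([14], Theorem A and Section 4) in general.

\begin{thm}
\label{duality}
Let $J$ and $J'$ be fine compactified Jacobians of a reduced connected projective curve $C$ over $\bar k$ with planar singularities. Let $j$ be the inclusion of the open subset of $J\times J'$ consisting of pairs $(E,F)$ in which at least one sheaf is invertible. Choose universal sheaves, and let $\Theta$ be the line bundle on this subset with fibres $\det\R\Gamma(E\tensor F)^{-1}$.

{\rm (a)} The sheaf $j_*\Theta$ is maximal Cohen-Macaulay and flat over both factors. It is the kernel of an equivalence $D(J')\to D(J)$.

{\rm (b)} For a flat family of integral curves with planar singularities, the line bundle $\Theta$ extends, \'etale locally on the base, to a flat family of the sheaves in {\rm (a)}.
\qed
\end{thm}

Part (b) is the relative form of [4], Theorem A, which is also used in [1],[2]. In these references $\Theta$ is normalised by line bundles pulled back from the two factors. This makes no difference to the statements, and neither does replacing $\Theta$ by its inverse.

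\smallskip

Put $T=X\times_BY$. This scheme is Gorenstein and flat over $B$, by Theorem \ref{jac} and Proposition \ref{smooth}. Let $j:U\to T$ be the open subset of pairs $(E,F)$ such that $E$ or $F$ is invertible on $C_t$. Its complement has codimension at least two in every fibre.

Universal sheaves exist \'etale locally on $X$ and $Y$, so \'etale locally on $U$ we can form the line bundle $\Theta$ with fibres
$$\det\R\Gamma\big(C_t,E\tensor F(-f)\big)^{-1}.$$
Two choices of the universal sheaves are locally isomorphic, and the isomorphisms are unique up to scalars. Since
$$\chi(E\tensor F(-f))=\chi(E)+\chi(F)-\chi(\OO_{C_t})-H\cdot f=-1+2+1-2=0,$$
scalars act trivially on the determinant. The local line bundles therefore glue canonically to give a line bundle $\Theta$ on $U$, defined over $k$. Set
$$\PP=j_*\Theta,$$
and regard $\PP$ as a sheaf on $X\times Y$.

\begin{thm}
\label{equiv}
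The sheaf $\PP$ is coherent, and the functor $\Phi:D(Y)\to D(X)$ which it defines is an equivalence.
\end{thm}

\begin{pf}
The formation of $\PP$ commutes with extension of the ground field, and an integral functor is an equivalence as soon as it becomes one over $\bar k$ ([15], Lemma 2.12). So assume that $k=\bar k$.

By Lemma \ref{cm} below, $\PP$ is a maximal Cohen-Macaulay sheaf on $T$. As $B$ is smooth and $T$ is flat over it, $\PP$ is flat over $B$, and its restriction to each fibre $X_t\times Y_t$ is maximal Cohen-Macaulay. That restriction is therefore the direct image of $\Theta|_{U_t}$. Tensoring with $\OO(-f)$ identifies $Y_t$ with another fine compactified Jacobian of $C_t$, so Theorem \ref{duality}(a) applies to it.

In particular $\PP$ is flat over $Y$. For a point $y\in Y_t$ we have $\Phi(\OO_y)=i_*\PP_y$, where $\PP_y$ is a sheaf on $X_t$ and $i:X_t\to X$ is the inclusion. For two points $y,y'$ of $Y_t$,
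\begin{equation}
\label{fibre}
\Ext^n_{X_t}(\PP_y,\PP_{y'})\isom\Ext^n_{Y_t}(\OO_y,\OO_{y'})\qquad\text{for all }n.
\end{equation}

We use the criterion of Bondal and Orlov ([7]; [8], Theorem 5.1). It says that $\Phi$ is fully faithful provided that each $\Phi(\OO_y)$ is simple, and that $\Ext^n_X(\Phi(\OO_y),\Phi(\OO_{y'}))$ vanishes unless $y=y'$ and $0\leq n\leq\dim Y$. Simplicity follows from (\ref{fibre}). The bounds on $n$ hold because we are dealing with sheaves on a smooth fourfold. Points in different fibres give sheaves with disjoint supports. If $y$ and $y'$ are distinct points of $Y_t$, then
$$\Ext^n_X(i_*\PP_y,i_*\PP_{y'})=\Hom_{D(X_t)}(\LL i^*i_*\PP_y,\PP_{y'}[n]).$$
The Koszul complex of the point $t\in B$ shows that $\LL i^*i_*\PP_y$ is bounded, and that its cohomology sheaves are direct sums of copies of $\PP_y$. So these groups vanish by (\ref{fibre}), and $\Phi$ is fully faithful.

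By Bridgeland's theorem ([8], Theorem 5.4), a fully faithful $\Phi$ is an equivalence if $\Phi(\OO_y)\tensor\omega_X\isom\Phi(\OO_y)$ for all $y$. This holds because the restriction of $\omega_X$ to $X_t$ is the dualizing sheaf of $X_t$, which is trivial by Theorem \ref{jac}.
\qed
\end{pf}

In the next two lemmas we continue to assume that $k=\bar k$.

\begin{lemma}
\label{cm}
The sheaf $\PP$ is a coherent, maximal Cohen-Macaulay sheaf on $T$.
\end{lemma}

\begin{pf}
The complement of $U$ has codimension at least two, and $j_*$ commutes with flat base change. So it is enough to find, locally in the smooth topology on $T$, some maximal Cohen-Macaulay sheaf extending $\Theta$. Over the open subset of $B$ where $C_t$ is integral, Theorem \ref{duality}(b) provides one.

Consider then a point $(E,F)$ of $T\setminus U$ lying over a curve $C_t$ of type (ii). A torsion-free sheaf of rank one on $C_t$ is isomorphic near each node to the structure sheaf or to the ideal of the node. If the second alternative holds at both nodes, the sheaf is a direct sum of sheaves on $V$ and $D$, and is not stable. Hence
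$$E\isom I_p\tensor L_0,\qquad F\isom I_q\tensor L_0'$$
for some nodes $p,q$, possibly equal, and line bundles $L_0,L_0'$.

Replace $B$ by an \'etale neighbourhood of $t$ over which $\CC$ has a section, so that the relative Picard space $P=\Pic(\CC/B)$ carries a universal line bundle. The space $P$ is smooth over $B$. By Lemma \ref{abel} below, the rule
$$(x,L,y,L')\longmapsto(I_x\tensor L,\,I_y\tensor L')$$
defines a smooth morphism to $T$ from a neighbourhood $W$ of $(p,L_0,q,L_0')$ in $\CC\times_BP\times_B\CC\times_BP$. Regard $x$ and $y$ as sections of the curve $\pi:\CC_W\to W$, and put $N=L\tensor L'(-f)$. Let $I_\Delta$ be the pull-back to $W$ of the ideal sheaf of the diagonal of $\CC\times_B\CC$.

The sheaf $I_x$ is a flat pull-back of that same ideal sheaf, so $\LL y^*I_x=I_\Delta$. Tensoring the ideal sequence of the section $y$ with $I_x\tensor N$ thus gives a triangle
$$I_x\Ltensor I_y\tensor N\lra I_x\tensor N\lra y_*(I_\Delta\tensor y^*N).$$
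Over the inverse image of $U$, one of the sheaves $I_x$, $I_y$ is invertible, and so is $I_\Delta$. Taking determinants of direct images, we find that the pull-back of $\Theta$ is the restriction of
$$(\det\R\pi_*(I_x\tensor N))^{-1}\tensor y^*N\tensor I_\Delta.$$
The first two factors are line bundles on all of $W$, since $I_x$ is flat over $W$. The third is maximal Cohen-Macaulay, because the diagonal is a Cohen-Macaulay subscheme of codimension one in the Cohen-Macaulay scheme $\CC\times_B\CC$. This is the required extension.
\qed
\end{pf}

\begin{lemma}
\label{abel}
Let $p$ be a node of $C_t$, and let $L_0$ be a line bundle such that $I_p\tensor L_0$ is a point of $X$. Then $(x,L)\mapsto I_x\tensor L$ defines a smooth morphism to $X$ from a neighbourhood of $(p,L_0)$ in $\CC\times_BP$. The same holds with $Y$ in place of $X$.
\end{lemma}

\begin{pf}
The morphism is defined because stability is an open condition. We check the infinitesimal lifting property. Let $R'\to R$ be a small extension of local Artinian $k$-algebras over $B$, let $(x,L)$ be an $R$-point extending $(p,L_0)$, and let $E'$ be a flat lift of $E=I_x\tensor L$ to $\CC_{R'}$.

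Choose an affine neighbourhood $G\subset C_t$ of $p$ on which $L$ is trivial. A trivialisation gives an injection $\phi:E|_G\to\OO$ with cokernel $\OO_x$. The obstruction to lifting $\phi$ to a map $\phi':E'|_G\to\OO$ lies in $\Ext^1_G(I_p,\OO_G)$, which is zero because $G$ is a Gorenstein curve and $I_p$ is torsion-free. The lift $\phi'$ is injective on the closed fibre. It is therefore injective, and its cokernel is flat over $R'$ of rank one. So the image of $\phi'$ is the ideal of a section $x'$ lifting $x$.

Away from $p$ the sheaf $E'$ is invertible and $\phi'$ is an isomorphism. Use $\phi'$ to glue the trivial bundle on $G$ to the restriction of $E'$ to the complement of $p$. The result is a line bundle $L'$ lifting $L$, with $E'\isom I_{x'}\tensor L'$.
\qed
\end{pf}


\section{Applications to rational points}

It remains to choose the surface $S$. Rational points of $Y$ will be detected by the following standard construction.

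\smallskip

Let $K$ be a field containing $k$, and let $E$ be a simple sheaf on $S_{\bar K}$ whose isomorphism class is Galois invariant. A choice of isomorphisms between $E$ and its conjugates satisfies the descent condition up to a 2-cocycle with values in $\bar K^*$. Write $\beta(E)\in\Br(K)$ for the class of this cocycle. It is compatible with extension of $K$. If $L$ is a line bundle with Galois invariant class, then
$$\beta(E\tensor L)=\beta(E)+\beta(L).$$
Moreover $\beta(L)=0$ if $L$ is defined over $K$, and if $L$ has sections then $\beta(L)$ is, up to sign, the class of the Brauer-Severi variety $|L|$.

\begin{lemma}
\label{brauer}
One has $\chi(E)\,\beta(E)=0$.
\end{lemma}

\begin{pf}
The chosen isomorphisms act semilinearly on each space $H^i(E)$, and compose correctly up to the given cocycle. Taking determinants shows that $h^i(E)\,\beta(E)=0$.
\qed
\end{pf}

\noindent{\it Proof of Theorem \ref{general}.}
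Let $Q\subset\bP^3_k$ be the quadric (\ref{quadric}). It has points over $k(\sqrt a)$ and over $k(\sqrt b)$, so it is rational over each of these fields. The corresponding Weil restrictions are then rational over $k$, and have dense sets of $k$-points. We can therefore choose closed points $Z_0$, $Z_a$, $Z_b$ of $Q$, with residue fields $k(\sqrt a)$, $k(\sqrt a)$, $k(\sqrt b)$ respectively, whose six geometric points are in general position. The blow-up $S$ of $Q$ in these points is a del Pezzo surface of degree two.

Let $h$ be the hyperplane class, and let $E_0$, $E_a$, $E_b$ be the exceptional divisors. The pencil of planes through $Z_0$ gives a conic bundle $S\to\bP^1_k$ with $f=h-E_0$, so that
$$H=3h-2E_0-E_a-E_b.$$
Define $X$ and $Y$ as in Section 2. They are Fourier-Mukai partners by Theorem \ref{equiv}. By Proposition \ref{sym}, $X$ is birational to $\Sym^2(Q)$. Sending a pair of points to the line joining them is a birational map from $\Sym^2(Q)$ to the Grassmannian of lines in $\bP^3_k$. Hence $X$ is rational.

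Each of the three quadratic subfields of $k(\sqrt a,\sqrt b)$ supplies an invariant divisor class meeting $H$ an odd number of times. Over $k(\sqrt a)$ the divisor $E_a$ splits into two curves, and if $e_a$ is one of them then $H\cdot e_a=1$. In the same way there is a curve $e_b$ over $k(\sqrt b)$ with $H\cdot e_b=1$. Over $k(\sqrt{ab})$ the form defining $Q$ is the norm form of the quaternion algebra $(a,u)$, so $Q$ is the product of two copies of the conic with this Brauer class. The class $r$ of either ruling is then Galois invariant, and
$$H\cdot r=3,\qquad\beta(\OO(r))=(a,u).$$

For (a), one of the classes $e_a+f$, $e_b+f$, $r$ is invariant over $K$. It has degree three on the curves of the net, so it defines a rational point of the generic fibre of $Y_K\to B_K$. That fibre is a torsor over the generic fibre of $X_K\to B_K$, so $Y_K$ is birational to $X_K$.

For (b), suppose first that $Y$ has a $K$-point. We may assume that none of $a$, $b$, $ab$ is a square in $K$, since otherwise one of the three groups is the whole of $K^*$. The point corresponds to a stable sheaf $E$ on $S_{\bar K}$ with Galois invariant class. Put $\beta=\beta(E)$. We have
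$$\chi(E)=2,\qquad\chi(E(e_a))=\chi(E(e_b))=3,\qquad\chi(E(r))=5.$$
Apply Lemma \ref{brauer} over $K$ and over its three quadratic extensions. We find that $2\beta=0$, that $\beta$ is split by $K(\sqrt a)$ and by $K(\sqrt b)$, and that $\beta+(a,u)$ is split by $K(\sqrt{ab})$. So there are elements $x,y,z\in K^*$ with
$$\beta=(a,x)=(b,y),\qquad(a,xu)=(ab,z).$$
The common slot theorem ([12], III.4.13) says that whenever $(c,s)=(d,s')$, this class is equal to both $(c,w)$ and $(d,w)$ for some $w$. In that case $s/w\in N_c(K)$ and $w\in N_{cd}(K)$. Applying this to our two equations gives
$$x\in N_a(K)\,N_{ab}(K),\qquad xu\in N_a(K)\,N_b(K),$$
and dividing proves the claim.

Finally, if $Y_K$ has a zero-cycle of odd degree, it has a point over an extension $K'$ of odd degree $d$. The norm from $K'$ to $K$ takes $N_c(K')$ into $N_c(K)$. So $u^d$ lies in $N_a(K)N_b(K)N_{ab}(K)$, and since this group contains all squares, it also contains $u$.
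\qed

\medskip

The failure of the Hasse principle for the condition in (b) is classical ([9], Exercise 5). We include the short argument.

\medskip

\noindent{\it Proof of Theorem \ref{main}.}
We first find a biquadratic extension $k(\sqrt a,\sqrt b)$ such that
\begin{equation}
\label{local}
\text{one of $a$, $b$, $ab$ is a square in $k_v$, for every place $v$ of $k$.}
\end{equation}
Let $a$ be any non-square. Let $\Sigma$ consist of the Archimedean places, the places over 2, and the places where $a$ is not a unit. Take a modulus $\mathfrak m$, supported on $\Sigma$, such that elements congruent to 1 modulo $\mathfrak m$ are squares in $k_v$ for all $v\in\Sigma$. By Chebotarev's theorem there is a prime $\mathfrak p\notin\Sigma$ which splits completely in $k(\sqrt a)$ and in the ray class field of $\mathfrak m$. Then $\mathfrak p$ has a generator $b$ congruent to 1 modulo $\mathfrak m$, and $k(\sqrt a,\sqrt b)$ has degree four. Now $b$ is a square at the places of $\Sigma$, and $a$ is a square at $\mathfrak p$. At any other place $a$ and $b$ are units and the residue characteristic is odd. This proves (\ref{local}).

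Let $\Omega$ be the set of places at which $ab$ is a square, and define a homomorphism
$$\psi:k^*\lra\tfrac12\Z/\Z,\qquad\psi(x)=\sum_{v\in\Omega}\inv_v(a,x).$$
Clearly $\psi$ vanishes on $N_a(k)$. It vanishes on $N_b(k)$ because $(a,x)=(b,x)$ over $k_v$ for $v\in\Omega$. Suppose that $x\in N_{ab}(k)$ and $v\notin\Omega$. By (\ref{local}), either $a$ or $b$ is a square in $k_v$, and in the second case $(a,x)=(ab,x)$ there. In both cases $\inv_v(a,x)=0$, so $\psi(x)=0$ by the reciprocity law.

Using Chebotarev's theorem again, choose finite places $v_1\in\Omega$ and $v_2\notin\Omega$ at which $a$ is not a square. The quaternion algebra ramified exactly at $v_1$ and $v_2$ is split by $k(\sqrt a)$, so its class is $(a,u)$ for some $u\in k^*$. Then $\psi(u)=\frac12$, and hence
$$u\notin N_a(k)\,N_b(k)\,N_{ab}(k).$$
Apply Theorem \ref{general} to $a$, $b$ and $u$. Part (b) shows that $Y$ has no zero-cycle of odd degree. Part (a), together with (\ref{local}), shows that $Y$ is rational over every $k_v$.
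\qed

\begin{eg}
Over $\Q$ one can start from the quadric
$$x_0^2-13x_1^2=5(x_2^2-17x_3^2).$$
Condition (\ref{local}) holds because 17 is a square at 2, 13 and $\infty$, and 13 is a square at 17. The algebra $(13,5)$ is ramified exactly at 5 and 13, and $221$ is a square at the first of these but not at the second. So $\psi(5)=\frac12$.
\end{eg}

Over larger fields, a partner of a rational variety can be arbitrarily far from having a point.

\begin{prop}
For every $m\geq1$ there is a field $k$, and a rational variety of dimension $4m$ over $k$, with a Fourier-Mukai partner on which every closed point has degree divisible by $2^m$.
\end{prop}

\begin{pf}
Take
$$k=\C(a_1,b_1,\dots,a_m,b_m)((u_1))\cdots((u_m)),$$
with its Henselian valuation $v$ of value group $\Z^m$. Let $X_i$ and $Y_i$ be given by Theorem \ref{general} for the triple $a_i,b_i,u_i$. The product of the $X_i$ is rational, and the exterior product of the kernels makes the product of the $Y_i$ a partner of it.

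Let $K$ be a finite extension of $k$ over which every $Y_i$ has a point, and let $\Gamma$ and $\kappa$ be its value group and residue field. If none of $a_i$, $b_i$, $a_ib_i$ is a square in $\kappa$, then Theorem \ref{general}(b) gives $v(u_i)\in2\Gamma$. Suppose that this happens for exactly $s$ values of $i$. Then $2^s$ divides $[\Gamma:\Z^m]$. The other $m-s$ values of $i$ give independent square roots in $\kappa$, so $2^{m-s}$ divides the residue degree. As the residue characteristic is zero, $[K:k]$ is the product of these two indices.
\qed
\end{pf}

\small

\section*{References}

[1] {\it N. Addington, B. Antieau, S. Frei, K. Honigs,} Rational points and derived equivalence, Compos. Math. {\bf 157} (2021), 1036-1050.

[2] {\it N. Addington, W. Donovan, C. Meachan,} Moduli spaces of torsion sheaves on K3 surfaces and derived equivalences, J. London Math. Soc. {\bf 93} (2016), 846-865.

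[3] {\it B. Antieau, D. Krashen, M. Ward,} Derived categories of torsors for abelian schemes, Adv. Math. {\bf 306} (2017), 1-23.

[4] {\it D. Arinkin,} Autoduality of compactified Jacobians for curves with plane singularities, J. Algebraic Geom. {\bf 22} (2013), 363-388.

[5] {\it A. Auel, M. Bernardara,} Semiorthogonal decompositions and birational geometry of del Pezzo surfaces over arbitrary fields, Proc. London Math. Soc. {\bf 117} (2018), 1-64.

[6] {\it M. Ballard, A. Duncan, A. Lamarche, P. McFaddin,} Derived categories and rationality of twisted forms of toric varieties, Preprint.

[7] {\it A.I. Bondal, D.O. Orlov,} Semiorthogonal decomposition for algebraic varieties, Preprint alg-geom/9506012.

[8] {\it T. Bridgeland,} Equivalences of triangulated categories and Fourier-Mukai transforms, Bull. London Math. Soc. {\bf 31} (1999), 25-34.

[9] {\it J.W.S. Cassels, A. Fr\"ohlich (eds.),} Algebraic number theory, Academic Press, London (1967).

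[10] {\it B. Hassett, Y. Tschinkel,} Rational points on K3 surfaces and derived equivalence, in: Brauer groups and obstruction problems, Progr. Math. {\bf 320}, Birkh\"auser (2017), 87-113.

[11] {\it D. Huybrechts, M. Lehn,} The geometry of moduli spaces of sheaves, 2nd edition, Cambridge University Press (2010).

[12] {\it T.Y. Lam,} Introduction to quadratic forms over fields, Grad. Studies Math. {\bf 67}, Amer. Math. Soc. (2005).

[13] {\it M. Melo, A. Rapagnetta, F. Viviani,} Fine compactified Jacobians of reduced curves, Trans. Amer. Math. Soc. {\bf 369} (2017), 5341-5402.

[14] {\it M. Melo, A. Rapagnetta, F. Viviani,} Fourier-Mukai and autoduality for compactified Jacobians II, Geom. Topol. {\bf 23} (2019), 2335-2395.

[15] {\it D.O. Orlov,} Derived categories of coherent sheaves on abelian varieties and equivalences between them, Izv. Math. {\bf 66} (2002), 569-594.

[16] {\it B. Poonen, M. Stoll,} The Cassels-Tate pairing on polarized abelian varieties, Ann. Math. {\bf 150} (1999), 1109-1149.

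[17] Stably irrational varieties with full exceptional collections, Preprint arXiv:2612.20802.

\end{document}
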